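\documentclass[11pt]{report}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbf G}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\dist}{dist}

\title{Weyl's Law for Self-Dual Automorphic Representations\\ of $GL_N(\A_\Q)$, Uniformly in the Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

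\begin{document}
\maketitle

\begin{abstract}
Let $N^{K(M)}_{\mathrm{sd}}(\lambda)$ count the self-dual cusp forms on $GL_N(\A_\Q)$ of principal congruence level $M$ and Laplacian eigenvalue at most $\lambda$. Kala determined its order of growth in $\lambda$ for fixed $M$, and posed the problem of letting the level grow. For every $N\ge2$ we prove an asymptotic formula, with explicit main term and with remainder, that is uniform in both $M$ and $\lambda$. No condition is placed on the factorization of $M$ or on its size relative to $\lambda$.

The count is transferred to a split classical group. The main local step realizes the dimension of the fixed vectors of a functorial lift as the trace of a test function. This function is the sum of one part with small support and another part with small Plancherel mass.
\end{abstract}

\chapter{Introduction}

Weyl's Law counts the cusp forms of a given level whose Laplacian eigenvalue lies below a large bound. For $GL_N$ it is due to M\"uller \cite{Mu}, and to Lapid--M\"uller \cite{LM} with a remainder. Other split groups were treated by Lindenstrauss--Venkatesh \cite{LV}, Finis--Matz \cite{FM} and Finis--Lapid \cite{FL2}. When the eigenvalue is bounded and the level grows, the count on $GL_N$ is given by the limit multiplicity theorem of Finis--Lapid--M\"uller \cite{FLM}.

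We study both regimes for the self-dual part of the spectrum. Let $K(M)$ be the product of $O(N)$ and the principal congruence subgroup of level $M$ in $GL_N(\widehat\Z)$. Put
$$N^{K(M)}_{\mathrm{sd}}(\lambda)=\sum_{\lambda(\Pi)\le\lambda}\dim\Pi^{K(M)},$$
where $\Pi$ runs over the self-dual cuspidal representations of $GL_N(\A_\Q)$. Write $N=2n$ or $2n+1$, and $d=n^2+n$. Kala \cite{Ka} proved that for fixed $M$ and large $\lambda$ this sum lies between two positive multiples of $\lambda^{d/2}$. He obtained an asymptotic formula when $N$ is even and $M=1$. Comparing this with Rohrlich's count of self-dual Artin representations \cite{Roh}, he raised the problem of asymptotics for fixed eigenvalue and growing level.

Two later works are close to this problem. Takanashi--Wakatsuki \cite{TW} find, under some conditions, the level asymptotics of a sum of \emph{twisted traces} on the spaces of fixed vectors, rather than of their dimensions. Dalal--Gerbelli-Gauthier \cite{DG} count self-dual representations of fixed conductor as a regular integral infinitesimal character grows.

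To state our result, let $\G$ be the split group $SO_{2n+1}$ if $N=2n$, and $Sp_{2n}$ if $N=2n+1$. Let $Z$ be its center and $\mu_v$ the Plancherel measure of $\G(\Q_v)$, with $\vol\G(\Z_p)=1$. We scale the Laplacian so that the spherical parameter $(s_1,\dots,s_N)$ has eigenvalue $\lambda_N-\frac12\sum s_i^2$, where $\lambda_N=(N^3-N)/24$. Put
$$\Lambda(T)=\vol(\G(\Q)\backslash\G(\A))\cdot\mu_\infty\{\pi\text{ spherical, with eigenvalue}\le\lambda_N+T^2\}.$$
This is positive for $T>0$, and it is a positive multiple of $T^d$ up to $O(T^{d-1})$ for $T\ge1$. Put also
$$c(M)=\epsilon(M)\sum_{z\in Z}\ \prod_{p^m\|M}\ \int\omega_\pi(z)\,\dim\Pi_\pi^{K(p^m)}\,d\mu_p(\pi).$$
The integral is over the tempered representations that are generic for a fixed Whittaker datum, whose choice is immaterial. Here $\omega_\pi$ is the central character and $\Pi_\pi$ is the lift to $GL_N(\Q_p)$. The factor $\epsilon(M)$ is $1$ for even $N$. For odd $N$ it is the number of even Dirichlet characters $\chi$ modulo $M$ with $\chi^2=1$.

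\begin{theorem}\label{main}
Let $N\ge2$. There is $\delta=\delta(N)>0$ such that for all $M\ge1$ and all $T\ge0$, with $Q=2M(1+T)$,
$$N^{K(M)}_{\mathrm{sd}}(\lambda_N+T^2)=c(M)\left(\Lambda(T)+O\left(\frac{(1+T)^{d}}{Q^{\delta}}+\frac{(1+T)^{d-1}}{\log Q}\right)\right).$$
The implied constant depends only on $N$. Moreover $c(M)=M^{d+N(N-1)/2+o(1)}$ as $M\to\infty$.
\end{theorem}

For fixed $M$ this is Weyl's Law with a power saving. The point of the theorem is its uniformity, which in particular solves Kala's problem on growing level.

\begin{corollary}
Fix $\lambda>\lambda_N$. As $M\to\infty$ through all positive integers,
$$N^{K(M)}_{\mathrm{sd}}(\lambda)=c(M)\,\Lambda\big(\sqrt{\lambda-\lambda_N}\big)\big(1+O_\lambda(1/\log M)\big).$$
\end{corollary}

The term with the logarithm comes only from the sharp cutoff. Smoothed counts have a power saving in $Q$ (Theorem \ref{smooth}). We also allow more general weights than $\dim\Pi^{K(M)}$ (Theorem \ref{sharp}). We do not optimize $\delta$, and for the representations of orthogonal type in even rank we prove only that they are negligible.

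\medskip
Let us describe the proof. As in \cite{Ka}, we descend to $\G$ by Arthur's classification \cite{Ar}. The inputs left open there have since been addressed in \cite{MW,AGIKMS,HD}. The difficulty is that the weight $\dim\Pi_p^{K(p^m)}$ lives on $GL_N$. We must write it as a trace on $\G(\Q_p)$, with control in both $p$ and $m$.

In Chapter \ref{ch:depth} we detect the generic representations of bounded depth by one character of a compact open subgroup. This follows Rodier \cite{Rod}, and a categorical form of the construction is due to Raskin \cite{Ra}. We also bound the depth of a representation by the depth of its parameter, up to a constant. For large $p$ this bound is due to Ganapathy--Varma \cite{GV}; see also \cite{Oi}.

In Chapter \ref{ch:test} we split the weight into two parts. The first part is the trace of a function with very small support. Here we combine Dat's theorem on central idempotents \cite{Dat} with regular characters of congruence subgroups, in the manner of Howe \cite{Ho}; compare \cite{LS}. The second part has small Plancherel mass. We realize it exactly, at a polynomial cost, by a quantitative case of the trace Paley--Wiener theorem \cite{BDK}.

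Chapter \ref{ch:upper} proves upper bounds that are uniform in the level. The estimate in the cusps goes back to Donnelly \cite{Do}. The use of Hecke operators to suppress the continuous spectrum is adapted from \cite{LV,FL2}.

In Chapter \ref{ch:asym} we multiply out the local decompositions. If the second part is chosen on a small divisor of $M$, we can afford its cost. If it is chosen on a large divisor, the term is negligible.

\chapter{Background}

This chapter fixes notation and states the results that we quote.

\section{Basic Definitions and Notation}

The letters $C$ and $\delta$ denote positive constants that depend only on $N$ and may change from line to line. The same holds for implied constants and for the word \emph{bounded}, except that implied constants may also depend on an arbitrary $\eps>0$. We use $\prod_{p^m\|M}Cm^C\ll M^\eps$ without comment.

The group $\G$ is as in the introduction. In Theorem \ref{arthur} and Propositions \ref{depth}, \ref{whit} and \ref{cusp} we also allow split $SO_{2n}$, $n\ge2$, with $N=2n$ and $d=n^2$. We take the Chevalley model in the standard representation, with upper triangular Borel subgroup $\mathbf B=\mathbf A\mathbf U$ and opposite $\bar{\mathbf B}$. In all cases $\dim\mathbf B=d$ and $\dim\G=2d-n$.

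Let $K_\infty$ be the maximal compact subgroup of $\G(\R)$ that preserves a fixed diagonal rational Euclidean form. We write $\|g\|_\infty$ for the operator norm, $\|g\|_p$ for the largest absolute value of an entry, and $\|g\|=\prod_v\|g\|_v$. Locally we put $G=\G(\Q_p)$ and $K_0=\G(\Z_p)$, and $K_m$ is the kernel of reduction modulo $p^m$. The groups $G_{x,r}$ and the depth are those of Moy--Prasad \cite{MP1,MP2}. Depth is constant on Bernstein components, and $K_m=G_{0,(m-1)+}$.

\begin{lemma}\label{poly}
Let $\mathbf X$ be $\G$, $\G\times\mathbf U$, or an affine space of bounded dimension. Let $P$ be a regular function on $\mathbf X$ over $\Z_p$, of bounded degree and not divisible by $p^{a+1}$. Then the proportion of $x\in\mathbf X(\Z_p)$ with $p^m\mid P(x)$ is $\ll p^{-\delta(m-a)}$.
\end{lemma}

For polynomials this is standard; see \cite[Appendix A]{FL1}. For groups, cover $K_0$ by the Weyl translates of the big cell.

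\section{Langlands Functoriality and Reciprocity}

We regard a local parameter $\varphi$ as a self-dual $N$-dimensional representation. Let $I_p$ be the inertia group at $p$.

A \emph{discrete pair} $(L,\sigma)$ is an essentially square-integrable representation $\sigma$ of a Levi subgroup $L$. Its \emph{class} is taken modulo conjugacy and unramified twists, and $I(\sigma)$ is its normalized induction. Every $\varphi$ comes from a discrete parameter of some $L$. We let $I(\varphi)=\bigoplus I(\sigma)$, summed over the packet of that discrete parameter, which has at most $2^N$ members. We use the following facts.

\begin{itemize}
\item[(F1)] For each Whittaker datum, $I(\varphi)$ has exactly one generic constituent \cite[Proposition 8.3.2]{Ar}, \cite{At}. At any place, $I(\varphi)$ has a spherical vector if and only if the corresponding standard module of $GL_N$ has one. That vector is then unique up to scalars.

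\item[(F2)] The \emph{inertial parameter} $\kappa(\pi)=\varphi_\pi|_{I_p}$ is constant on Bernstein components and compatible with parabolic induction \cite{Mou,Xu}.

\item[(F3)] Let $G'$ be the group of the same type and of rank $n+1$, with parabolic subgroup $P=(GL_1\times G)V$. Let $\pi$ be tempered and $\chi$ unitary. Let $r=\chi\otimes\varphi_\pi$, with the extra summand $\chi^2$ if $\G=SO_{2n+1}$, so that $\dim r=\dim V$. The composite of the standard intertwining operators from $P$ to $\bar P$ and back is a scalar $j(\chi\otimes\pi)$. By \cite[Proposition 2.3.1]{Ar},
$$|j(\chi\otimes\pi)|\asymp p^{-a(r)}\,|L(0,r)/L(1,r)|^2,$$
where $a(r)$ is the conductor exponent.
\end{itemize}

A global parameter is \emph{generic} if it is a sum $\Psi=\Pi_1\boxplus\dots\boxplus\Pi_k$ of distinct self-dual cuspidal representations of the appropriate type. We say that a self-dual cuspidal $\Pi$ has \emph{type} $\G$ if it is itself a parameter of $\G$. For $SO_{2n+1}$ this means that $\Pi$ is symplectic. For $Sp_{2n}$ and $SO_{2n}$ it means that $\Pi$ is orthogonal with trivial central character.

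\begin{theorem}[{\cite[Theorems 1.5.1, 1.5.2, Proposition 8.3.2]{Ar}}]\label{arthur}
The discrete spectrum is a sum of spaces $L^2_\Psi$ indexed by the discrete Arthur parameters. Let $\Psi$ be generic, with localizations $\varphi_v$.

a) If $\G\neq SO_{2n}$, then up to semisimplification $L^2_\Psi$ is a summand of $\bigotimes_vI(\varphi_v)$. It is the whole product when $k=1$.

b) Let $\psi$ be a generic character of $\mathbf U(\Q)\backslash\mathbf U(\A)$, and suppose that $\Psi_\infty$ is spherical. Then $L^2_\Psi$ contains a representation that is $\psi_p$-generic at every $p$. It is spherical at $\infty$ and wherever $\Psi$ and $\psi$ are unramified.
\end{theorem}

A parameter, generic or not, is unramified wherever one of its representations is \cite[Lemma 4.1.1]{Ta}.

Let $L^2_{\mathrm{gen}}$ be the sum of the $L^2_\Psi$ with $\Psi$ generic, and let $L^2_{\mathrm{deg}}$ be its orthogonal complement in $L^2(\G(\Q)\backslash\G(\A))$. The space $L^2_{\mathrm{gen}}$ is cuspidal. Indeed, the Satake parameters of a residual representation are those of an isobaric sum containing some cuspidal $\tau$ and $\tau^\vee$ as separate summands. For generic $\Psi$ the Jacquet--Shalika theorem excludes this.

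\section{Fixed Vectors and the Spherical Transform}

Bernstein's proof of uniform admissibility \cite{Be} gives $\dim\pi^{K_m}\le p^{Cm}$ for irreducible representations of $G$ and of its Levi subgroups. For $GL_N$ we need the sharp exponent; see also \cite[Lemma A.1]{MS}.

\begin{lemma}\label{gl}
Let $\Pi$ be the standard module of $GL_N(\Q_p)$ with parameter $\varphi$. Then $\dim\Pi^{K(p^m)}$ depends only on $\varphi|_{I_p\times SU(2)}$, vanishes unless $\depth\varphi\le m-1$, and is $\ll m^Np^{mN(N-1)/2}$.
\end{lemma}

\begin{proof}
Unramified twists of the inducing data do not change the restriction to $GL_N(\Z_p)$. The second claim is depth preservation for $GL_N$ \cite{Yu}. By parabolic induction the last claim reduces to supercuspidal $\Pi$. By \cite[\S2]{La}, a $K(p^m)$-fixed Whittaker function is then supported on Iwasawa components whose simple roots have valuation $O(m)$. It is determined by its restriction to $GL_{N-1}$. There we have $O(m^{N-1})$ such components, and each contributes at most $p^{mN(N-1)/2}$ double cosets.
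\end{proof}

Generic representations of $GL_N$ are irreducible standard modules, so the lemma applies to the local components of cusp forms.

A spherical unitary representation of $\G(\R)$, or its lift, has a parameter $\nu\in\C^n$ with bounded real part. Its eigenvalue is $\lambda_N+t^2$, where $t^2=-\sum\nu_j^2$. We take $t$ in $[0,\infty)\cup i(0,\sqrt{\lambda_N}]$, so that $\|\nu\|=|t|+O(1)$.

We have $\Lambda'(t)\ll(1+t)^{d-1}$. Let $h$ be even, entire of exponential type $H$, and rapidly decreasing on $\R$. Then $h(t)$ is the transform of a smooth bi-$K_\infty$-invariant function $f_h$ supported in $\|g\|_\infty\le e^{CH}$, and
$$\vol(\G(\Q)\backslash\G(\A))\,f_h(1)=\int_0^\infty h\,d\Lambda.$$

For $\mu\in\R^n$ we also use functions $f_\mu$ as in \cite{DKV}. They are bi-$K_\infty$-invariant and have a fixed compact support. On the unitary dual they satisfy
$$0\le\hat f_\mu(\nu)\ll_A\sum_{w}(1+\|w\nu-i\mu\|)^{-A},\qquad \hat f_\mu(\nu)\ge1\ \text{ if }\ \|\operatorname{Im}\nu-\mu\|\le n,$$
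where $w$ runs over the Weyl group. One can take $\hat f_\mu$ to be the squared absolute value of $\sum_w\phi(c(w\nu-i\mu))$. Here $\phi$ is a Paley--Wiener function, nonnegative on $i\R^n$, with $\phi(0)=2$, and $c$ is small. The sum of $f_\mu(1)$ over $\mu\in\Z^n$ with $\|\mu\|\ll T$ is $\ll T^d$ for $T\geq1$.

\chapter{Depth}\label{ch:depth}

We first compare the depth of a representation with that of its parameter. We then detect the generic representations of bounded depth and count their inertial parameters. All groups in this chapter are $p$-adic, and $\psi_0$ is an additive character with kernel $\Z_p$.

\section{Bounds on Depth}

\begin{proposition}\label{depth}
a) There are integers $b_p\ge0$, zero for all but finitely many $p$, such that $\depth\pi\le\depth\varphi_\pi+b_p$ for every irreducible $\pi$.

b) If $\pi^{K_m}\ne0$ with $m\geq1$, then $\depth\varphi_\pi\le Cm$.
\end{proposition}

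\begin{proof}
By (F2) we may assume that $\pi$ is tempered. Let $\mathcal A$ be the intertwining operator from $P$ to $\bar P$ in (F3).

b) Choose $\chi$ unramified with $L(0,r)/L(1,r)\ll1$. Let $K'_m$ be the congruence subgroup of $G'$. Let $\phi$ be the $K'_m$-fixed section supported on $PK'_m$ whose value at $1$ is a unit vector $v\in\pi^{K_m}$. Put $c=p^{-m\dim V}$, and compute norms by integrating over $\bar V$ and $V$. Then $\|\phi\|^2=c$, and $\mathcal A\phi=cv$ on $V\cap K'_m$. Hence $|j|\,c=\|\mathcal A\phi\|^2\ge c^3$. Now (F3) gives $\depth\varphi_\pi\le a(r)\le Cm$.

a) For large $p$ we may take $b_p=0$ by \cite[Corollary 10.6.4]{GV}. So fix $p$, and suppose that $\depth\pi-\depth\varphi_\pi\to\infty$ along a sequence. Write $\depth\pi=2m+O(1)$ with $m\in\Z$, and put $s=\lceil3m/2\rceil$.

By \cite{MP1}, $\pi$ contains a nondegenerate minimal $K$-type at one of finitely many optimal points. Extend its character to $K_s$. We obtain a unit vector $v$ and $X\in\g$ such that
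$$\pi(\exp Y)v=\psi_0(\tr XY)\,v\qquad(Y\in p^s\g(\Z_p)),$$
and such that $p^{2m}X$ stays in a compact set with no nilpotent element. Passing to a subsequence, we have $p^{2m}X\to X_0$ with $X_0$ not nilpotent.

Fix $y_0\in\Q_p^\times$ that is not an eigenvalue of $X_0$, and put $y=p^{-2m}y_0$. In the Lie algebra $\mathfrak l$ of $GL_1\times G$ let $\Xi=(y,X,-y)$ and $\Xi_0=(y_0,X_0,-y_0)$. Let $\chi$ be unitary with $\chi(\exp a)=\psi_0(2ya)$ for $a\in p^2\Z_p$. Far along the sequence the depth of $\chi$ exceeds that of $\varphi_\pi$. So $r$ has no $L$-factor, and (F3) gives
\begin{equation}\label{j1}
|j(\chi\otimes\pi)|\asymp_p|y|^{-\dim V}.
\end{equation}

We now bound $j$ directly. Let $*$ denote the dual lattice under the trace form. Put
$$\mathcal L=\mathfrak v(\Z_p),\qquad\mathcal L'=2[\Xi_0,\mathcal L]^*\subset\bar{\mathfrak v},\qquad\mathfrak j=p^m\mathcal L'\oplus p^s\mathfrak l(\Z_p)\oplus p^m\mathcal L.$$
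For large $m$ the set $J=\exp\mathfrak j$ is a group with an Iwahori decomposition. It is normalized by $V^+=\exp(\frac12p^m\mathcal L)$. Since $\tr(\Xi[\mathfrak j,\mathfrak j])\subset2\Z_p$, the formula $\theta(\exp Y)=\psi_0(\tr\Xi Y)$ defines a character of $J$. Let $\phi$ be the $(J,\theta)$-equivariant section supported on $PJ$ with $\phi(1)=v$.

We claim that $\mathcal A\phi(\exp u)\ne0$ with $u\in\mathfrak v$ forces $\exp u\in V^+$. Put $g=\exp u$ and $\mathfrak h=\mathfrak{gl}_1\oplus\bar{\mathfrak v}$. Compare the left and right equivariance of $\mathcal A\phi$ at $g$ on $\mathfrak h\cap\Ad(g)\mathfrak j$. This gives $Y\in\mathfrak j^*$ with
$$\Ad(g)(\Xi+Y)\in\Xi+\mathfrak h^\perp=\Xi+\g+\bar{\mathfrak v}.$$
Hence $g^{-1}$ carries the isotropic line fixed by $\bar P$ to an eigenline of $p^{2m}(\Xi+Y)$ with eigenvalue $-y_0$. These matrices tend uniformly to $\Xi_0$, for which $-y_0$ is a simple eigenvalue. So $u\to0$ uniformly. The $\mathfrak v$-component of the displayed relation now reads
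$$[\Xi_0,u]+o(\|u\|)=p^{2m}Y_{\mathfrak v}\in\tfrac12p^m[\Xi_0,\mathcal L].$$
The ultrametric inequality proves the claim.

For $g\in V^+$ we have $\bar vg\in PJ$ with $\bar v\in\bar V$ only if $\bar v\in J$. So $\|\mathcal A\phi(g)\|\le\vol(J\cap\bar V)$. Both intertwining integrals that compute $j\,\phi(1)$ thus have compact support, and analytic continuation does not affect them. We obtain
$$|j|\le\vol(V^+)\vol(J\cap\bar V)\ll_pp^{-2m\dim V}\,|\det(\ad\Xi_0|\mathfrak v)|^{-1}.$$
Together with \eqref{j1} this gives $|\det(1-X_0/y_0)|\ll_p1$, with a constant independent of $y_0$. Letting $y_0\to0$ shows that $X_0$ is nilpotent, a contradiction.
\end{proof}

From now on we take $b_2\ge2$ and write $m'=m+b_p$.

\section{Whittaker Vectors}

Let $m\ge1$. Let $\psi$ be a generic character of $U$ of \emph{conductor} $m$. This means that on each simple root group it is trivial on $p^m\Z_p$ but not on $p^{m-1}\Z_p$. Extend it to $J_m=\mathbf U(\Z_p)K_m$, trivially on $K_m$. Let $e_m$ be the idempotent of $(J_m,\psi)$, and let $\Gamma_m=\Ind_{J_m}^{K_0}\psi$. Then $e_m(1)=\dim\Gamma_m\le p^{md}$.

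\begin{proposition}\label{whit}
Let $\pi$ be irreducible. Then $\pi(e_m)$ has rank one if $\pi$ is $\psi$-generic of depth $\le m-1$. Otherwise it is zero.
\end{proposition}

\begin{proof}
Suppose that $\pi$ is generic of depth $\le m-1$. Its Whittaker functional is nonzero on some vector $v$ fixed by a group $G_{x,(m-1)+}$. Translating by $U$, we may take $x$ in the standard apartment. As $\psi$ is trivial on $U\cap G_{x,(m-1)+}$, we have $\alpha(x)\le0$ for every simple root $\alpha$. Hence $v$ is fixed by $\bar B\cap K_m$. So the functional takes the same value on $\pi(e_m)v$ as on $v$, and $\pi(e_m)\ne0$.

By the uniqueness of Whittaker models, it remains to show that the image of $\pi(e_m)$ injects into the twisted Jacquet module. Let $v\neq0$ lie in this image. For $s\ge0$ let $x_s$ be the point with $\alpha(x_s)=s$ for all simple $\alpha$. Put
$$U_s=U\cap G_{x_s,0},\qquad H_s=G_{x_s,(m-1+s)+}.$$
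Then $U_s$ normalizes $H_s$, the character $\psi$ is trivial on $U\cap H_s$, and $\bar B\cap H_s\subset K_m$. So the $\psi$-average $v_s$ of $v$ over $U_s$ is fixed by $H_s$. We must show that no $v_s$ vanishes.

Suppose that $s>0$ is minimal with $v_s=0$. Take $s'$ slightly smaller than $s$, and put $r=m-1+s$. Then $\bar B\cap H_{s'}=\bar B\cap G_{x_s,r}$ and $U\cap G_{x_s,r}\subset U_{s'}$. So $v_{s'}$ is an eigenvector of $G_{x_s,r}$, with a character $\xi$ that is trivial on $G_{x_s,r+}$. The vector $v_s$ is a weighted sum of the translates of $v_{s'}$ by $U_s/U_{s'}$. It is nonzero if these translates have distinct characters.

By the Moy--Prasad isomorphism, $G_{x_s,r}/G_{x_s,r+}$ is the sum of the spaces of height $i$ in $\g(\mathbb F_p)$ with $s(i-1)\in\Z$. The group $U_s/U_{s'}$ acts on it as a subgroup of $\mathbf U(\mathbb F_p)$ that preserves the grading by $si$ modulo $\Z$. The character $\xi$ corresponds to a linear form on $\g(\mathbb F_p)$ that is nonzero on each simple root space and zero in all other heights. Every $\bar B$-conjugate of this form is still nonzero on each simple root space.

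Let $u=\bar bw\bar b'\in\mathbf U(\mathbb F_p)$ fix the form. Then a $\bar B$-conjugate of the form vanishes on $\Ad(w)\bar{\mathfrak b}$, which contains a simple root space unless $w=1$. Thus $u\in U\cap\bar B=1$. The characters are therefore distinct and $v_s\neq0$, a contradiction.
\end{proof}

Every irreducible representation of $K_0$ occurs in some $\pi$, so $\Gamma_m$ is multiplicity free. A generic $\pi$ of depth $\le m-1$ contains exactly one constituent $\rho(\pi)$ of $\Gamma_m$. This constituent depends only on the Bernstein component of $\pi$. Indeed, the representation induced from the supercuspidal support has one generic constituent, and its restriction to $K_0$ is unchanged by unramified twists.

\section{Inertial Parameters}

Let $\mathcal I_m$ be the set of restrictions to $I_p$ of the self-dual $N$-dimensional parameters of depth $\le m-1$.

\begin{lemma}\label{count}
We have $|\mathcal I_m|\ll p^{mn}$. The number of $\kappa\in\mathcal I_m$ that are not multiplicity free is $\ll p^{m(n-1)}$. If $N=2n$, the number with $\det\kappa\ne1$ is $\ll p^{mn-1}$.
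\end{lemma}

\begin{proof}
Extend $\kappa$ to a representation of the Weil group with finite image. By Jordan's theorem it becomes a sum of characters over a Galois extension $E/\Q_p$ of bounded degree. The number of such fields $E$ is bounded.

We obtain $N$ characters $\xi_i$ of $\mathcal O_E^\times$, which are trivial when $|x-1|<p^{1-m}$. Their multiset is stable under inversion and under the Galois group. By Frobenius reciprocity it determines $\kappa$ up to a bounded number of choices. There are boundedly many characters with $\xi^2=1$. The other $\xi_i$ form $n'\le n$ distinct pairs $\{\xi,\xi^{-1}\}$. If $n'=n$, then all the $\xi_i$ are distinct and $\kappa$ is multiplicity free.

Consider a Galois orbit of $k$ pairs. The stabilizer $H$ of one pair acts on $\xi$ through a homomorphism $\iota:H\to\{\pm1\}$. Put
$$S=\{x\in\mathcal O_E^\times: h(x)=x^{\iota(h)}\text{ for all }h\in H\}.$$
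Since $\xi(x)^{|H|}=\xi(\prod_hh(x)^{\iota(h)})$, the restriction $\xi|_S$ determines $\xi$ up to a bounded number of choices. Let $E'=E^{\ker\iota}$. Then $S$ is the unit group of the field $E^H$ of degree $k$, or else the norm-one group of $E'/E^H$.

For odd $p$, the elements of $S$ with $|x-1|<p^{1-m}$ have index $p^{k(m-1)}$ among those with $|x-1|<1$. The latter have index $\ll p^k$ in $S$, and index $\ll p^{k-1}$ if $E'/\Q_p$ is ramified. For $p=2$ there are finitely many groups $S$, each of dimension $k$, and the total index is $\ll2^{mk}$. Multiplying over the orbits gives $\ll p^{mn'}$ choices. This proves the first two claims.

Suppose finally that $N=2n$, that $n'=n$, and that every $E'$ is unramified. Then $I_p$ fixes each $\xi_i$. So $\kappa$ is a sum of $n$ pairs of mutually inverse characters, and $\det\kappa=1$. In every other case we save a factor $p$.
\end{proof}

\begin{corollary}\label{mass}
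Let $\mathcal K\subset\mathcal I_m$. Every generic $\pi$ with $\kappa(\pi)\in\mathcal K$ contains a constituent $\rho(\pi)$ of $\Gamma_{m'}$. The number of these constituents is $\ll|\mathcal K|$, and the sum of their dimensions is $\ll p^{md}(|\mathcal K|/p^{mn})^{1/2}$.
\end{corollary}

\begin{proof}
The first claim follows from Propositions \ref{depth} and \ref{whit}. A given $\kappa$ comes from a bounded number of classes of discrete parameters, and hence from a bounded number of Bernstein components. For the last claim use Cauchy--Schwarz and $\sum_\rho(\dim\rho)^2\le p^{m'(2d-n)}$.
\end{proof}

\chapter{Test Functions}\label{ch:test}

We now realize weights as traces. The first construction is exact, but has a polynomial cost. The second is cheap, but misses a small part of the spectrum. Proposition \ref{split} combines them. The groups are still $p$-adic.

We say that $f\in C_c^\infty(G)$ has \emph{size} $\le R$ if $|f|\le R$, its support lies in $\|g\|\le R$, and it is bi-invariant under some $K_k$ with $p^k\le R$.

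\section{Functions of Polynomial Size}

\begin{proposition}\label{pw}
Let $w$ be a function on the classes of discrete pairs, with $|w|\le1$, that vanishes unless $\depth\sigma\le m-1$. Then there is $f$ of size $\le p^{Cm}$ such that $\tr I(\sigma)(f)=w(\sigma)$ for every discrete pair.
\end{proposition}

\begin{proof}
Let $(L,\sigma)$ be unitary of depth $\le m-1$. The Euler--Poincar\'e function of Schneider--Stuhler \cite[III.4]{SS} is a pseudo-coefficient of $\sigma$, and its non-elliptic regular orbital integrals vanish. It is an alternating sum of the characters of facet stabilizers on fixed vectors of level $m+O(1)$.

Restrict this function to the common kernel of the unramified characters of $L$, and rescale it by a bounded factor. We get a function $h_\sigma$ on $L$ of size $\le p^{Cm}$, supported on compact elements. Its trace on a discrete series $\sigma'$ is $1$ if $\sigma'$ is an unramified twist of $\sigma$, and $0$ otherwise. In particular, by linear independence there are at most $p^{Cm}$ classes of depth $\le m-1$.

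Let $A_m$ be the $m$-th congruence subgroup of the split central torus of $L$. It acts trivially on every representation of depth $\le m-1$, and $h_\sigma$ is invariant under it. Put $\Delta(l)=\det(1-\Ad(l)|\g/\mathfrak l)$. For compact $l$, the number $\Delta(al)$ is a product of factors $1-\alpha(a)u$, where $u$ is a unit and $\alpha$ is a nonzero root. Hence for a suitable constant $C_1$ the proportion $\omega(l)$ of $a\in A_m$ with $|\Delta(al)|\ge p^{-C_1m}$ is at least $1/2$. Define
$$h'(l)=h_\sigma(l)\,|\Delta(l)|^{1/2}\,\omega(l)^{-1}\,\mathbf 1_{|\Delta(l)|\ge p^{-C_1m}}.$$
This function has size $\le p^{Cm}$.

Push the measure $dk\,h'(l)\,dl$ forward under the map $K_0\times L\to G$, $(k,l)\mapsto klk^{-1}$. On the support, the Jacobian has a maximal minor of absolute value $\ge p^{-Cm}$. By Hensel's lemma the image is a function $f_\sigma$ of size $\le p^{Cm}$. For $\pi$ of finite length, with character $\Theta_\pi$,
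$$\tr\pi(f_\sigma)=\int_Lh'(l)\,\Theta_\pi(l)\,dl.$$

Take $\pi=I(\sigma')$ with $(L',\sigma')$ of depth $\le m-1$. Only compact elliptic elements of $L$ contribute. By the formula for induced characters, the trace depends only on the class of $\sigma'$, and it vanishes unless $L'$ contains a conjugate of $L$. If $L'=L$, then $|\Delta|^{1/2}\Theta_\pi=\sum_s\Theta_{s\sigma'}$ on elliptic elements, where $s$ runs over $N_G(L)/L$. This sum is $A_m$-invariant, so averaging over $A_m$ removes both the cutoff and $\omega^{-1}$. The trace is then $\sum_s\tr(s\sigma')(h_\sigma)$. It is a positive integer if the two classes agree, and zero otherwise.

The matrix $\tr I(\sigma')(f_\sigma)$ is thus block triangular, with at most $n+1$ blocks. The diagonal blocks are diagonal, with entries $\ge1$. The order of the matrix and its entries are at most $p^{Cm}$, so the entries of its inverse are also at most $p^{Cm}$. A combination $f'$ of the $f_\sigma$, of size $\le p^{Cm}$, therefore has the required traces in depth $\le m-1$.

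It remains to apply the Bernstein projector onto depth $\le m-1$. By \cite[Theorem 1.6]{BKV}, this projector is the limit of the sums $\sum_{x\in\Sigma}(-1)^{\dim x}e_{G_{x,(m-1)+}}$ over the facets of growing convex subcomplexes $\Sigma$ of the building. By the stabilization proved in \cite[\S\S4--5]{BKV}, its convolution with $e_{K_k}$, $k\geq m$, is attained once $\Sigma$ contains the chambers all of whose simple affine roots are $\le k-m$ at the origin. These chambers lie within distance $O(k)$ of the origin. So the projection of $f'$ has size $\le p^{Cm}$, and we take it for $f$.
\end{proof}

\section{Functions of Small Support}

Let $\mathfrak z$ be an element of the Bernstein center that is constant on every component. By Dat's theorem \cite{Dat}, see also \cite[Theorem 1.3]{BK}, the distribution $\mathfrak z$ is supported on compact elements. For an irreducible representation $\rho$ of $K_0$, let $e_\rho$ be its central idempotent.

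\begin{proposition}\label{small}
Let $0<\eta\le1/4$ and $m\ge1$, with $m\ge3$ if $p=2$. Apart from a set of constituents $\rho$ of $\Gamma_m$ of total dimension $\ll p^{m(d-\delta\eta)}$, the function $\mathfrak z*e_\rho$ is supported in $\|g\|\le p^{\eta m}$ for every such $\mathfrak z$.
\end{proposition}

\begin{proof}
Let $m=1$. By \cite[\S6]{MP2}, all irreducible representations that contain $\rho$ lie in one Bernstein component. It is the component obtained by compact induction from the cuspidal support of $\rho$, which lives on a hyperspecial subgroup of a Levi. Hence $\mathfrak z*e_\rho$ is a multiple of $e_\rho$.

Let $m\ge2$ and $j=\lceil\eta m\rceil$. Let $\g^\vee$ be the dual of $\g(\Z_p)$ under the trace form. The characters of the abelian group $K_{m-j}/K_m$ are
$$\psi_X(\exp Y)=\psi_0(p^{-m}\tr XY),\qquad X\in\g^\vee/p^j\g^\vee.$$
Fix a power $b$ of $2$ such that $b\g^\vee$ consists of integral matrices for all $p$. Let $D(X)$ be the discriminant of the characteristic polynomial of $bX$.

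Over any field, a nilpotent matrix $g$ that commutes with a matrix $X$ having distinct eigenvalues is zero. By the Nullstellensatz over $\Z$ there is thus $C_0\geq1$ with the following property. Each $(\disc(X)g_{ik})^{C_0}$ lies in the ideal generated by the entries of $[X,g]$ and the non-leading coefficients of the characteristic polynomial of $g$. Call $X$ \emph{regular} if $C_0\,v_p(D(X))<j$. This condition is invariant under $K_0$.

Let $X$ be regular, and let $e_X$ be the idempotent of $\psi_X$. Suppose that $(\mathfrak z*e_X)(g)\ne0$. By Dat's theorem we may assume that $g$ is compact, after moving it within $gK_{m-j}$. Since $\mathfrak z*e_X=e_X*\mathfrak z*e_X$, the element $g$ intertwines $\psi_X$. By lattice duality,
$$\Ad(g)X_1=X_2\quad\text{for some }X_1,X_2\in X+p^j\g^\vee.$$
Write $\|g\|=p^k$. Then $p^kg$ is integral, has a unit entry, and commutes with $bX$ modulo $p^j$. As $g$ is compact, the non-leading coefficients of the characteristic polynomial of $p^kg$ are divisible by $p^k$. Hence
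$$\min(j,k)\le C_0\,v_p(D(X))<j,$$
and so $k\le j-1<\eta m$. If $\rho$ lies over regular characters, then $e_\rho=\sum_Xe_X*e_\rho$ with $X$ regular. This gives the support bound.

The restriction of $\Gamma_m$ to $K_{m-j}$ is a sum of $K_0$-conjugates of $\bigoplus_X\psi_X$. Here $X$ runs over the elements whose restriction to $\mathfrak u$ is the form defining $\psi$. After conjugation by the adjoint torus, these form a fixed affine space: the translate of $\mathfrak b$ by a principal nilpotent element of $\bar{\mathfrak u}$. The polynomial $D$ does not vanish identically on it. By Lemma \ref{poly}, the proportion of irregular $X$ is $\ll p^{-\delta j}$.
\end{proof}

\section{Splitting a Weight}

A \emph{weight of level} $p^m$ is a function $w$ of the parameter $\varphi$, with $0\le w\le1$. It must depend only on $\varphi|_{I_p\times SU(2)}$ and vanish unless $\depth\varphi\le m-1$. We fix $\psi$ of conductor $m'$.

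\begin{proposition}\label{split}
Let $w$ be a weight of level $p^m$, and let $0<\eta\le1/4$. There are functions $f^{\mathrm g},f^{\mathrm b}$, and a self-adjoint idempotent $e^{\mathrm b}$ in the group algebra of $K_0/K_{m'}$, with the following properties.

a) For every discrete pair, $\tr I(\sigma)(f^{\mathrm g}+f^{\mathrm b})$ equals $w(\varphi_\sigma)$ if $I(\sigma)$ is $\psi$-generic, and $0$ otherwise.

b) We have $f^{\mathrm g}=e_{m'}*f^{\mathrm g}*e_{m'}$, and $f^{\mathrm g}$ is supported in $\|g\|\le p^{\eta m'}$. For irreducible unitary $\pi$ we have $\|\pi(f^{\mathrm g})\|\le1$, and $\pi(f^{\mathrm g})=0$ unless $\kappa(\pi)\in\mathcal I_m$.

c) The function $f^{\mathrm b}$ has size $\le p^{Cm'}$, and $0\le\tr I(\sigma)(f^{\mathrm b})\le\tr I(\sigma)(e^{\mathrm b})$. Moreover $e^{\mathrm b}(1)\ll p^{m(d-\delta\eta)}$.
\end{proposition}

\begin{proof}
Call a constituent $\rho$ of $\Gamma_{m'}$ \emph{bad} in two cases. The first is that it is excluded in Proposition \ref{small}. The second is that $\rho=\rho(\pi)$ for some $\pi$ whose inertial parameter lies in $\mathcal I_m$ and is not multiplicity free. Put $e^{\mathrm b}=\sum_{\rho\text{ bad}}e_\rho*e_{m'}$. Then $e^{\mathrm b}(1)$ is the sum of the dimensions of the bad $\rho$. Proposition \ref{small}, Lemma \ref{count} and Corollary \ref{mass} bound it as stated.

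If $\kappa=\varphi|_{I_p}$ is multiplicity free, then $\varphi$ is trivial on $SU(2)$, so $w(\varphi)$ depends only on $\kappa$. Let $\mathfrak z$ take this value on the components with such an inertial parameter, and the value $0$ on all others. Put
$$f^{\mathrm g}=\mathfrak z*(e_{m'}-e^{\mathrm b}).$$
Let $f^{\mathrm b}$ be given by Proposition \ref{pw} for the function $\sigma\mapsto w(\varphi_\sigma)\tr I(\sigma)(e^{\mathrm b})$. Then b) and c) hold. If $w(\varphi_\sigma)\ne0$, then $\tr I(\sigma)(e_{m'})$ is $1$ or $0$ according as $I(\sigma)$ is generic or not. This gives a).
\end{proof}

\chapter{Upper Bounds}\label{ch:upper}

We bound in turn the mass of cusp forms in the cusps, the noncentral geometric terms, and the degenerate spectrum. We then deduce upper bounds for self-dual representations. From here on the groups are adelic, $T\ge1$, and $Q=2MT$.

Let $\mathfrak S$ be a Siegel set. It consists of the elements $uak$, with $u$ in a compact subset of $\mathbf U(\R)$, with $a\in\mathbf A(\R)^0$ satisfying $a^\alpha\gg1$ for all simple $\alpha$, and with $k\in K_\infty\G(\widehat\Z)$. For $Y\ge1$ let $\mathfrak S_Y$ be the part where $a^\alpha\le Y$ for all simple $\alpha$. Let $\Omega_Y$ be its image in $\G(\Q)\backslash\G(\A)$. The complement of $\Omega_Y$ has volume $\ll1/Y$.

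Let $q$ be prime to $M$. We write $e_{M,q}$ for the following tensor product: the idempotent of $K_\infty$, the idempotents $e_{m'}$ for $p^m\|M$, and the idempotent of the principal congruence subgroup of level $q$ at the other primes. Its finite part has value $\ll q^CM^d$ at $1$. For a test function $F$ we put $\mathcal K_F(x)=\sum_{\gamma\in\G(\Q)}F(x^{-1}\gamma x)$.

\section{Tools}

\begin{proposition}\label{cusp}
a) Let $e$ be a self-adjoint idempotent in the group algebra of $\G(\Z/q)$, $q\geq 1$. Let $\mathcal B$ be an orthonormal basis of the $K_\infty$-fixed cusp forms in its image with $\|\nu\|\le T$. Then $|\mathcal B|\ll e(1)T^d(qT)^\eps$.

b) For the idempotent $e_{M,q}$ we have
$$\sum_{\phi\in\mathcal B}\int_{\Omega_Y^c}|\phi|^2\ll q^CQ^{d+\eps}(Y^{-1}+Q^{-\delta}).$$
\end{proposition}

\begin{proof}
a) Let $\alpha$ be a simple root, and let $V$ be the radical of the corresponding maximal parabolic subgroup. A cusp form $\phi$ of level $q$ has mean zero on the sets $\mathcal Fx$, where $\mathcal F\subset V(\R)$ is a fundamental domain of size $q^C$. For $x=uak\in\mathfrak S$, the set $x^{-1}\mathcal Fx$ has diameter $\ll q^C/a^\alpha$. Write $\phi(x)$ as the average of $\phi(x)-\phi(vx)$ over $v\in\mathcal F$, and use $\|\nabla\phi\|_2\ll T$. This shows that the $L^2$-norm of $\phi$ on $a^\alpha>Y'$ is $\ll q^CT/Y'$. Each $\phi\in\mathcal B$ therefore has mass at most $(2qT)^{-1}$ outside $\mathfrak S_{Y'}$, for $Y'=(2qT)^C$.

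Let $\beta$ be the normalized indicator function of a ball of radius $c/T$ in the symmetric space, with $c$ small. Its transform has absolute value $\ge1/2$ when $\|\nu\|\le T$. Bessel's inequality and $|e|\le e(1)$ give
$$\sum_{\phi\in\mathcal B}|\phi(x)|^2\ll e(1)T^d\,\#\{\gamma\in\G(\Z):\dist(\gamma x,x)\le2c/T\}.$$
Divide these $\gamma$ into a bounded number of classes according to the position of $x^{-1}\gamma x$ near $K_\infty$. For $\gamma_1,\gamma_2$ in one class, $x^{-1}\gamma_1^{-1}\gamma_2x$ is close to $1$. The integral matrix $\gamma_1^{-1}\gamma_2$ is then upper unipotent, and it moves $x$ by $O(1/T)$. Choosing its root coordinates in order of height gives $\ll\prod_{\alpha>0}(1+a^\alpha/T)$ possibilities.

The Haar measure contains the factor $\prod_{\alpha>0}a^{-\alpha}$. So the integral of this count over $\mathfrak S_{Y'}$ is $\ll(\log2qT)^n$, which proves a).

b) Let $k$ be the finite component of $x$. Now $k^{-1}\gamma k$ must lie in the group $\prod J_{m'}$, and the same holds for $\gamma_1^{-1}\gamma_2$. Put $M'=\prod p^{m'}\ll M$. Let $\gamma\in\mathbf U(\Z)$, and let $b$ be the greatest common divisor of $M'$ and the entries of $\gamma-1$.

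Apply Lemma \ref{poly} to the entries of $k^{-1}\gamma k$ below the diagonal. Their divisibility is controlled by their values at the long Weyl element. The proportion of admissible $k$ is thus $\ll M^\eps(b/M)^\delta$. The number of relevant $\gamma\equiv1\pmod b$ is $\ll\prod_{\alpha>0}(1+a^\alpha/(bT))$. So the mass in $\mathfrak S_{Y'}\setminus\mathfrak S_Y$ is
$$\ll q^CQ^{d+\eps}\sum_{b\mid M'}(b/M)^\delta\big(Y^{-1}+(bT)^{-1}\big).$$
The mass outside $\mathfrak S_{Y'}$ is $\ll|\mathcal B|/Q$.
\end{proof}

Call $F\in C_c^\infty(\G(\A))$ \emph{$R$-admissible} if the following conditions hold:
\begin{itemize}
\item $F=e_{M,q}*F*e_{M,q}$ for some $q\le R$;
\item $F$ is supported in $\|g\|\le R$;
\item $\|\pi(F)\|\le R(1+\|\nu_\pi\|/T)^{-3d}$ for all irreducible unitary $\pi$.
\end{itemize}

\begin{proposition}\label{geom}
If $F$ is $R$-admissible, then $F\ll R^CQ^d$, and
$$\int_{\Omega_Y}\mathcal K_F(x)\,dx=\vol(\Omega_Y)\sum_{z\in Z}F(z)+O\big((RY)^CQ^{d-\delta}\big).$$
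\end{proposition}

\begin{proof}
Let $\Delta$ be the Laplacian. The Plancherel formula gives $\|(\Delta/T^2)^iF\|_2^2\ll R^CQ^d$ for $0\le i\le d$. Let $J$ be the compact open group underlying $e_{M,q}$, and let $o$ be the base point of the symmetric space. The functions $|\Delta^iF|$ are bi-invariant under $K_\infty J$. In $\G(\A)/K_\infty J$, the orbit of $g$ under $K_\infty J$ contains $\gg\mathcal N(g)$ points with disjoint balls of radius $1/T$, where
$$\mathcal N(g)=\big(1+T\min(1,\dist(g_\infty o,o))\big)\prod_{p\mid M}[J_p:J_p\cap g_pJ_pg_p^{-1}].$$
Here we use that $K_\infty^0$ fixes no nonzero tangent vector at $o$. The elliptic Sobolev inequality on these balls gives
$$|F(g)|^2\,\mathcal N(g)\ll T^d\vol(J)^{-1}R^CQ^d\ll R^CQ^{2d}.$$

Put $H=(2RY)^C$. An element $\gamma$ that contributes on $\mathfrak S_Y$ has numerators and denominators at most $H$, so there are at most $H^C$ of them. By Cauchy--Schwarz it suffices to show, for each noncentral $\gamma$, that
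$$\int_{\mathfrak S_Y}\mathcal N(x^{-1}\gamma x)^{-1}dx\ll H^C(MT)^{-\delta}.$$
The integral is a product of local factors.

At infinity, consider the squared Hilbert--Schmidt norm of $x^{-1}\gamma x$ minus that of $1$. Where this is small, it is comparable to $\dist(\gamma xo,xo)^2$. It is a Laurent polynomial of bounded degree in the coordinates of $x=ua$, and its coefficients are rational with denominators $\le H^C$. It is nonzero because $\gamma$ is not central. The Remez inequality for sublevel sets bounds the factor by $H^CT^{-\delta}$.

At $p\mid M$, the factor is the probability that $g^{-1}jg\in J_p$, where $g=k^{-1}\gamma k$, $k\in K_0$ and $j\in J_p$. Let $D$ be a common denominator of $\gamma^{\pm1}$. Since $\gamma$ does not lie in every Borel subgroup, some entry $P(k,u)$ of $D^2g^{-1}ug$ below the diagonal is a nonzero function on $\G\times\mathbf U$. Integral points are Zariski dense and the degree is bounded. So $P$ takes a nonzero integer value $P_0\ll H^C$ at one of a fixed finite set of such points.

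If $j\in uK_{m'}$, our event implies $p^{m'}\mid P(k,u)$. By Lemma \ref{poly}, the product of the factors at $p\mid M$ is $\ll M^\eps(|P_0|/M)^\delta$.
\end{proof}

\section{The Degenerate Spectrum}

We write the Satake parameter at a prime $\ell$ as $y=(y_1,\dots,y_n)$. Let $\mathcal P$ be a set of primes $\ell\le X$ not dividing $qM$, and let $\zeta=(\zeta_\ell)$ be nonzero complex numbers indexed by $\mathcal P$. A representation \emph{follows} $\zeta$ if for each $\ell\in\mathcal P$ there is a nonzero $\beta\in\{0,\pm1\}^n$ with $|y^\beta/\zeta_\ell-1|\le c_0$. The constant $c_0>0$ is chosen in the next lemma.

\begin{lemma}\label{amp}
For a suitable $c_0$ there is a spherical Hecke operator $\mathcal A_\zeta$ at the primes in $\mathcal P$, with support and norm bounded by $X^C$, that has the following properties. It is nonnegative on unitary representations, it is $\ge1$ on those that follow $\zeta$, and $\mathcal A_\zeta(1)\ll1/|\mathcal P|$.
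\end{lemma}

\begin{proof}
The spherical Hecke algebra at $\ell$ is the polynomial ring in the elementary symmetric functions $x=(x_1,\dots,x_n)$ of the $y_i+y_i^{-1}$. These are real on unitary representations. Put
$$P(x)=\prod_{\beta\ne0}\frac{y^\beta-\zeta_\ell}{1+|\zeta_\ell|},\qquad B(x)=\Big(1+\sum x_i^2\Big)^{C_1}.$$
If $C_1$ is large, then $|P|^2\ll c_0^2B$ wherever $|y^\beta/\zeta_\ell-1|\le c_0$ for some $\beta$.

The spherical Plancherel density is comparable to the Sato--Tate density, uniformly in $\ell$. By compactness in $\zeta_\ell\in\mathbb P^1(\C)$, the means of $|P|^2$ and $B$ are both $\asymp1$. So for some $c\asymp1$ the real polynomial $\tau_\ell=2B-c|P|^2$ has mean zero and bounded $L^2$-norm. For small $c_0$ it is $\ge1$ on the set above. We take $\mathcal A_\zeta=(|\mathcal P|^{-1}\sum_\ell\tau_\ell)^2$.
\end{proof}

For a closed subspace $\mathcal D$ of $L^2$, with orthogonal projection $P_{\mathcal D}$, put $\mathfrak m_Y(\mathcal D)=\tr(\mathbf 1_{\Omega_Y}P_{\mathcal D}\mathbf 1_{\Omega_Y})$. If the operator $F$ is $\ge P_{\mathcal D}$, then $\mathfrak m_Y(\mathcal D)\le\int_{\Omega_Y}\mathcal K_F$.

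\begin{proposition}\label{deg}
Let $q\le Q$. Let $\mathcal D$ be the part of $e_{M,q}L^2_{\mathrm{deg}}$ on which $\|\nu\|\le T$ and $\kappa(\pi_p)\in\mathcal I_m$ for all $p^m\|M$. Then $\mathfrak m_Y(\mathcal D)\ll(qY)^CQ^{d-\delta}$.
\end{proposition}

\begin{proof}
Let $X=Q^{\eta_0}$ with $\eta_0>0$ small, and let $\mathcal P$ consist of the primes $\ell\le X$ that do not divide $qM$. We may assume that $Q$ is large, since otherwise the trivial amplifier suffices below. Then $|\mathcal P|\gg X^{3/4}$.

Every point of the spectrum of $\mathcal D$ follows a sequence $(\chi(\ell)\ell^{s})$ exactly, where $\chi$ is a Dirichlet character and $s\in\C$. There are two cases.

A nongeneric discrete parameter contains a summand $\tau\boxtimes[b]$ with $b\ge2$ and $\tau$ self-dual on $GL_k$. We take $\chi=\omega_\tau$ and $s=k(b-1)/2$. As $\chi$ is quadratic and unramified outside $qM$, there are $\ll Q^\eps$ choices in all.

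A point of the continuous spectrum is induced from a Levi subgroup with a factor $GL_k$. We obtain $\chi$ and $s\in i\R$ from the central character on that factor. Then $s=\beta\cdot\nu$ for some $\beta\in\{0,\pm1\}^n$. By (F2), the restriction of $\chi$ to $\Z_p^\times$ is the determinant of a subrepresentation of $\kappa(\pi_p)$ for $p\mid M$. At the other primes its conductor divides $q$.

For a constituent $\rho=\otimes\rho_p$ of $\bigotimes\Gamma_{m'}$, let $\mathcal X_\rho$ be the set of $\chi$ that occur in the continuous part of $e_\rho\mathcal D$. By Lemma \ref{count} and Corollary \ref{mass},
$$\sum_\rho|\mathcal X_\rho|\ll qM^{n+\eps}.$$
By Cauchy--Schwarz, the $\rho$ with $|\mathcal X_\rho|>X^{1/2}$ have total dimension $\ll qM^{d+\eps}X^{-1/4}$. For these $\rho$ put $\mathcal A_{\mu,\rho}=1$.

Consider any other $\rho$, and let $\mu\in\Z^n$. When $\|\operatorname{Im}\nu-\mu\|\le n$, the possible values of $s$ are approximated within $c_0/(2\log X)$ by $O(\log X)$ numbers. So each such point of $e_\rho\mathcal D$ follows one of $\ll X^{1/2}Q^\eps$ sequences $\zeta$. Let $\mathcal A_{\mu,\rho}$ be the sum of the corresponding $\mathcal A_\zeta$. Put
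$$F=\sum_{\|\mu\|\le T+n}\ \sum_\rho f_\mu*\mathcal A_{\mu,\rho}*e_\rho*e_{M,q}.$$
Then $F\ge P_{\mathcal D}$. The function $F$ is $R$-admissible with $R\ll qX^C$, because the idempotents $e_\rho$ are mutually orthogonal. Also $|F(z)|\le F(1)\ll q^CQ^{d+\eps}X^{-1/4}$. Proposition \ref{geom} gives
$$\mathfrak m_Y(\mathcal D)\ll q^CQ^{d+\eps}X^{-1/4}+(qXY)^CQ^{d-\delta}.$$
A small choice of $\eta_0$ completes the proof.
\end{proof}

\section{Statement and Proof of Theorem \ref{upper}}

Let $\mathcal F_N(M)$ be the set of self-dual cuspidal $\Pi$ on $GL_N$ that are spherical at $\infty$ and outside $M$, and whose parameter has depth $\le m-1$ at each $p^m\|M$. It contains every self-dual cuspidal $\Pi$ with $\Pi^{K(M)}\ne0$.

\begin{theorem}\label{upper}
a) The number of $\Pi\in\mathcal F_N(M)$ with $\|\nu\|\le T$ is $\ll Q^{d+\eps}$.

b) If $N=2n$, the number of these $\Pi$ that are orthogonal is $\ll Q^{d-\delta}$.
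\end{theorem}

\begin{proof}
Choose a global generic character $\psi$ that has conductor $m'$ at $p^m\|M$ and is unramified elsewhere. It is obtained by scaling the standard character by $\prod p^{-m'}$.

By Theorem \ref{arthur} and Propositions \ref{depth} and \ref{whit}, each $\Pi$ of type $\G$ gives a cusp form in the image of $e_{M,1}$. Distinct $\Pi$ give orthogonal forms. By Proposition \ref{cusp} there are $\ll Q^{d+\eps}$ such $\Pi$. For odd $N$, every $\Pi$ is the twist of one of type $\G$ by one of $\ll M^\eps$ quadratic characters. So a) will follow from b).

Let $N=2n$, and let $\Pi$ be orthogonal with central character $\chi$. If $\chi=1$, then $n\ge2$ and $\Pi$ has type $SO_{2n}$. The argument just given bounds the number of these $\Pi$ by $Q^{n^2+\eps}$.

There are $\ll M^\eps$ other characters $\chi$. Fix one, of conductor $f$. It is even, and $\Pi\boxplus\chi$ is a generic parameter of $Sp_{2n}$, a group with the same value of $d$. So $\Pi$ gives a cusp form on $Sp_{2n}$ in the image of $e_{M,1}$. We bound the number of these forms in two ways.

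At $p\mid f$, the inertial parameter of $\Pi_p$ has nontrivial determinant. By Lemma \ref{count} and Corollary \ref{mass}, the corresponding $\rho_p$ have total dimension $\ll p^{md-1/2}$. Apply Proposition \ref{cusp} a) to the sum of the idempotents $e_\rho*e_{M,1}$ over these $\rho$. This gives the bound $Q^{d+\eps}f^{-1/2}$.

Next let $X=Y=Q^{\eta_0}$ with $\eta_0$ small, and suppose that $f\le X^{\eta_1}$ with $\eta_1$ small. We may assume that $Q$ is large. By Linnik's theorem \cite[Chapter 18]{IK}, there are at least $X^{1/2}$ primes $\ell\le X$ with $\ell\nmid M$ and $\chi(\ell)=-1$. At these primes our forms follow the constant sequence $\zeta_\ell=-1$. Apply Proposition \ref{geom} to $\sum_\mu f_\mu*\mathcal A_\zeta*e_{M,1}$, and use Proposition \ref{cusp} b) outside $\Omega_Y$. This gives the bound
$$Q^dX^{-1/2}+(XY)^CQ^{d-\delta}+Q^{d+\eps}(Y^{-1}+Q^{-\delta}).$$
For every $f$, one of the two bounds saves a fixed power of $Q$.
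\end{proof}

\chapter{Asymptotics}\label{ch:asym}

We first prove a smoothed formula for arbitrary weights. We then remove the smoothing and deduce Theorem \ref{main}.

For each $p^m\|M$ let $w_p$ be a weight of level $p^m$. Put $w(\Pi)=\prod w_p(\Pi_p)$ and
$$c(w)=\sum_{z\in Z}\ \prod_{p\mid M}\ \int_{\pi\text{ generic}}\omega_\pi(z)\,w_p(\varphi_\pi)\,d\mu_p(\pi).$$
This is $|Z|$ times the integral of $\prod w_p$ over the tuples whose central characters have trivial product on $Z$. By Proposition \ref{whit}, $0\le c(w)\ll M^d$. In the first two sections, sums over $\Pi$ range over the $\Pi\in\mathcal F_N(M)$ of type $\G$.

\section{Statement and Proof of Theorem \ref{smooth}}

\begin{theorem}\label{smooth}
There are $\eta_1,\delta>0$, depending only on $N$, with the following property. Let $h$ be even, entire of exponential type $\le\eta_1\log Q$, and rapidly decreasing on $\R$. Suppose that $|h(t)|\le Q^{\eta_1}(1+|t|/T)^{-3d}$ for $t\in\R\cup i[0,\sqrt{\lambda_N}]$. Then
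$$\sum_\Pi w(\Pi)\,h(t(\Pi))=c(w)\int_0^\infty h\,d\Lambda+O(Q^{d-\delta}).$$
\end{theorem}

\begin{proof}
Let $\eta>0$ be small, to be fixed below, and let $\eta_1\le\eta$. Apply Proposition \ref{split} at each $p\mid M$. For a factorization $M=M_1M_2$ into coprime integers, put
$$F=f_h\otimes\bigotimes_{p\mid M_1}f_p^{\mathrm b}\otimes\bigotimes_{p\mid M_2}f_p^{\mathrm g}\otimes\bigotimes_{p\nmid M}\mathbf 1_{\G(\Z_p)}.$$
There are $\ll Q^\eps$ factorizations. By (F1), Theorem \ref{arthur} and Proposition \ref{split} a), the sum over them of $\sum_\Pi\tr(F|L^2_\Pi)$ is the left side of the theorem. By the Plancherel formula, the sum of $\vol(\G(\Q)\backslash\G(\A))\sum_zF(z)$ is the main term. It therefore suffices to prove, for each $F$, that
\begin{equation}\label{each}
\sum_\Pi\tr(F|L^2_\Pi)=\vol(\G(\Q)\backslash\G(\A))\sum_{z\in Z}F(z)+O(Q^{d-\delta}).
\end{equation}

1) Suppose that $M_1\le Q^\eta$. Then $F$ is $R$-admissible for the level $M_2$, with $R\ll Q^{C\eta}$. We apply Chapter \ref{ch:upper} with $M_2$ in place of $M$, noting that $2M_2T\ge Q^{1-\eta}$. We have
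$$\tr(F|L^2_{\mathrm{gen}})=\int_{\Omega_Y}\mathcal K_F-\tr(\mathbf 1_{\Omega_Y}P_{\mathrm{deg}}F\mathbf 1_{\Omega_Y})+\tr(\mathbf 1_{\Omega_Y^c}P_{\mathrm{gen}}F\mathbf 1_{\Omega_Y^c}).$$
Proposition \ref{geom} evaluates the first term.

For the other two terms, split the spectrum into the ranges $\|\nu\|\le T$ and $2^{k-1}T<\|\nu\|\le2^kT$. On the $k$-th range $F$ has norm $\ll R\,2^{-3dk}$. It vanishes unless $\kappa(\pi_p)\in\mathcal I_m$ for all $p^m\|M_2$. So Proposition \ref{deg} bounds the second term, and Proposition \ref{cusp} b) bounds the third. The total error is
$$\ll(RY)^CQ^{d-\delta}+R^CQ^{d+\eps}Y^{-1}.$$
Taking $Y$ to be a small fixed power of $Q$ gives $O(R^CQ^{d-\delta})$.

Next we remove the parameters $\Psi=\Pi_1\boxplus\dots\boxplus\Pi_k$ with $k\ge2$. By Proposition \ref{whit} and uniform admissibility, each contributes $\ll R^C(1+\|\nu\|/T)^{-3d}$. By Propositions \ref{split} b) and \ref{depth} b), it contributes only if every $\Pi_i$ lies in $\mathcal F_{N_i}(M^*)$, for a fixed $M^*\ll R^CM_2$.

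Put $n_i=\lfloor N_i/2\rfloor$. Then $\sum(n_i^2+n_i)\le d-2$, unless the partition of $N$ is $(2n,1)$. In that case the summand of rank $2n$ is orthogonal. Summands of rank one are quadratic characters, of which there are $\ll Q^\eps$. Theorem \ref{upper} therefore bounds the whole contribution by $R^CQ^{d-\delta}$.

The exponents $C$ and $\delta$ in this step do not depend on $\eta$. We fix $\eta$ so small that $R^C\ll Q^{\delta/2}$. This proves \eqref{each} in the present case.

2) Suppose that $M_1>Q^\eta$. Let $e$ be the product of the $e_p^{\mathrm b}$ for $p\mid M_1$ and the $e_{m'}$ for $p\mid M_2$. Then $e(1)\ll M^{d+\eps}M_1^{-\delta\eta}$. By Proposition \ref{split}, the trace of the finite part of $F$ on each $\bigotimes I(\varphi_p)$ is bounded by that of $e$. Proposition \ref{cusp} a), summed over dyadic ranges, bounds the left side of \eqref{each} by
$$Q^{\eta_1+\eps}\,e(1)\,T^d\ll Q^{d+\eta_1-\delta\eta^2+\eps}.$$
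The Plancherel formula gives the same bound for $F(z)$. We choose $\eta_1<\delta\eta^2/2$.
\end{proof}

\section{Statement and Proof of Theorem \ref{sharp}}

\begin{theorem}\label{sharp}
For $0\le T_0\le T$ we have
$$\sum_{\lambda(\Pi)\le\lambda_N+T_0^2}w(\Pi)=c(w)\Lambda(T_0)+O\left(\frac{c(w)T^{d-1}}{\log Q}+Q^{d-\delta}\right).$$
\end{theorem}

\begin{proof}
Put $H=\eta_2\log Q$, with $\eta_2$ small compared with $\eta_1$. By Theorem \ref{upper} we may assume that $Q$ is large, so that $H\ge1$.

Fix $\phi(x)=\int\hat\phi(\xi)e^{ix\xi}d\xi$, where $\hat\phi$ is smooth, even, positive on $(-1,1)$ and zero elsewhere. We choose it so that $\phi\ge0$ on $\R$ and $\int\phi=1$. Then $\phi\gg1$ on $[-1,1]$, and for real $x,y$ we have
$$\phi(iy)\gg e^{|y|/2},\qquad\phi(x+iy)\ll_Ae^{|y|}(1+|x|)^{-A}.$$

The function $h(t)=\phi(2Ht)$ is nonnegative on the spectrum. Theorem \ref{smooth} gives
\begin{equation}\label{exc}
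\sum_{t(\Pi)\in i\R}w(\Pi)\,e^{H|t(\Pi)|}\ll c(w)/H+Q^{d-\delta}.
\end{equation}
For $u\ge0$ take $h(t)=\phi(H(t-u))+\phi(H(t+u))$, and apply Theorem \ref{smooth} with $T+u$ in place of $T$. The imaginary parameters are controlled by \eqref{exc}. We obtain
\begin{equation}\label{loc}
\sum_{t(\Pi)\in[u,u+1/H]}w(\Pi)\ll c(w)(1+u)^{d-1}/H+(M(T+u))^{d-\delta}.
\end{equation}

Finally take $h(t)=\int_{-T_0}^{T_0}H\phi(H(t-u))\,du$. On the imaginary axis $h(t)\ll e^{H|t|}$. For $t\ge0$,
$$h(t)-\mathbf 1_{[0,T_0]}(t)\ll_A(1+H|t-T_0|)^{-A}.$$
By \eqref{exc} and \eqref{loc}, replacing $h$ by the sharp cutoff changes the sum in Theorem \ref{smooth} by an admissible error. The same is true of the integral, since $\Lambda'(t)\ll(1+t)^{d-1}$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Put $D=N(N-1)/2$. By Lemma \ref{gl}, the function
$$w_p=\frac{\dim\Pi_p^{K(p^m)}}{Cm^Np^{mD}}$$
is a weight of level $p^m$. The product of the normalizing factors is $\ll M^{D+\eps}$. We apply Theorem \ref{sharp}, taking $T_0$ to be the $T$ of Theorem \ref{main} and the scale to be $1+T_0$. This counts the representations of type $\G$.

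If $N$ is even, the remaining $\Pi$ are orthogonal. By Theorem \ref{upper} they contribute $\ll M^{D+\eps}Q^{d-\delta}$.

If $N$ is odd, every $\Pi$ with $\Pi^{K(M)}\ne0$ is uniquely of the form $\Pi_0\otimes\chi$. Here $\Pi_0$ has type $\G$, and $\chi=\omega_\Pi$ is even, has $\chi^2=1$, and has conductor dividing $M$. Twisting by such a $\chi$ changes neither the eigenvalue nor the dimension of the $K(M)$-fixed vectors. This accounts for the factor $\epsilon(M)\ll M^\eps$.

In both cases we obtain
$$N^{K(M)}_{\mathrm{sd}}(\lambda_N+T^2)=c(M)\Lambda(T)+O\left(\frac{c(M)(1+T)^{d-1}}{\log Q}+M^{D+\eps}Q^{d-\delta}\right),$$
together with $c(M)\ll M^{d+D+\eps}$. It remains to show that $c(M)\gg M^{d+D-\eps}$.

By positivity we may restrict each local integral to the principal series induced from unitary characters $\xi$ of $\mathbf A(\Q_p)$ that are trivial on $Z$ and on the $m$-th congruence subgroup. The lift of such a representation is a principal series. The dimension of its space of $K(p^m)$-fixed vectors is the number of flags over $\Z/p^m$, which is at least $p^{mD}$.

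The product formula for the Plancherel density shows that the family with a given restriction to $\mathbf A(\Z_p)$ has measure $\gg\prod_{\alpha>0}p^{a(\xi\circ\alpha^\vee)}$. There are $\gg p^{mn}$ such restrictions. If $p^m$ exceeds a constant, then at least half of them satisfy $p^{a(\xi\circ\alpha^\vee)}\gg p^m$ for all $n^2$ positive roots. If $p^m$ is bounded, we use the unramified family.

The local integral is therefore $\gg p^{m(n+n^2+D)}$. Multiplying over $p\mid M$ gives $c(M)\gg M^{d+D-\eps}$. After decreasing $\delta$, this completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{Ar} J. Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloq. Publ. 61, 2013.

\bibitem{At} H. Atobe, On the uniqueness of generic representations in an $L$-packet, IMRN (2017).

\bibitem{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez, S. W. Shin, Local intertwining relations and co-tempered $A$-parameters of classical groups, arXiv:2410.13504.

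\bibitem{Be} J. Bernstein, All reductive $p$-adic groups are tame, Funct. Anal. Appl. 8 (1974).

\bibitem{BDK} J. Bernstein, P. Deligne, D. Kazhdan, Trace Paley--Wiener theorem for reductive $p$-adic groups, J. Analyse Math. 47 (1986).

\bibitem{BKV} R. Bezrukavnikov, D. Kazhdan, Y. Varshavsky, On the depth $r$ Bernstein projector, Selecta Math. 22 (2016), arXiv:1504.01353.

\bibitem{BK} A. Braverman, D. Kazhdan, with an appendix by R. Bezrukavnikov, Bernstein components via Bernstein center, Selecta Math. 22 (2016), arXiv:1512.08637.

\bibitem{DG} R. Dalal, M. Gerbelli-Gauthier, Root number equidistribution for self-dual automorphic representations on $GL_N$, arXiv:2410.01976.

\bibitem{Dat} J.-F. Dat, Quelques propri\'et\'es des idempotents centraux des groupes $p$-adiques, J. Reine Angew. Math. 554 (2003).

\bibitem{Do} H. Donnelly, On the cuspidal spectrum for finite volume symmetric spaces, J. Differential Geom. 17 (1982).

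\bibitem{DKV} J. J. Duistermaat, J. A. C. Kolk, V. S. Varadarajan, Spectra of compact locally symmetric manifolds of negative curvature, Invent. Math. 52 (1979).

\bibitem{FL1} T. Finis, E. Lapid, An approximation principle for congruence subgroups, J. Eur. Math. Soc. 20 (2018).

\bibitem{FL2} T. Finis, E. Lapid, On the remainder term of the Weyl law for congruence subgroups of Chevalley groups, Duke Math. J. 170 (2021).

\bibitem{FLM} T. Finis, E. Lapid, W. M\"uller, Limit multiplicities for principal congruence subgroups of $GL(n)$ and $SL(n)$, J. Inst. Math. Jussieu 14 (2015).

\bibitem{FM} T. Finis, J. Matz, On the asymptotics of Hecke operators for reductive groups, arXiv:1905.09078.

\bibitem{GV} R. Ganapathy, S. Varma, On the local Langlands correspondence for split classical groups over local function fields, J. Inst. Math. Jussieu 16 (2017).

\bibitem{HD} C. Halleck-Dub\'e, The weighted fundamental lemma for non-split groups, arXiv:2611.26750.

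\bibitem{Ho} R. Howe, Some qualitative results on the representation theory of $Gl_n$ over a $p$-adic field, Pacific J. Math. 73 (1977).

\bibitem{IK} H. Iwaniec, E. Kowalski, \emph{Analytic number theory}, AMS Colloq. Publ. 53, 2004.

\bibitem{Ka} V. Kala, \emph{Density of self-dual automorphic representations of $GL_n(\A_\Q)$}, Ph.D. thesis, Purdue University, 2014, arXiv:1406.0385.

\bibitem{La} E. Lapid, On the support of matrix coefficients of supercuspidal representations of the general linear group over a local non-archimedean field, arXiv:1802.07154.

\bibitem{LM} E. Lapid, W. M\"uller, Spectral asymptotics for arithmetic quotients of $SL(n,\R)/SO(n)$, Duke Math. J. 149 (2009).

\bibitem{LS} E. Lapid, M. Shusterman, Supercuspidal, discrete, and elliptic densities for reductive groups over non-archimedean local fields, arXiv:2611.09555.

\bibitem{LV} E. Lindenstrauss, A. Venkatesh, Existence and Weyl's law for spherical cusp forms, Geom. Funct. Anal. 17 (2007).

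\bibitem{MS} S. Marshall, S. W. Shin, Endoscopy and cohomology in a tower of congruence manifolds for $U(n,1)$, Forum Math. Sigma 7 (2019).

\bibitem{MW} C. Moeglin, J.-L. Waldspurger, \emph{Stabilisation de la formule des traces tordue}, Progr. Math. 316--317, 2016.

\bibitem{Mou} A. Moussaoui, Centre de Bernstein dual pour les groupes classiques, Represent. Theory 21 (2017).

\bibitem{MP1} A. Moy, G. Prasad, Unrefined minimal $K$-types for $p$-adic groups, Invent. Math. 116 (1994).

\bibitem{MP2} A. Moy, G. Prasad, Jacquet functors and unrefined minimal $K$-types, Comment. Math. Helv. 71 (1996).

\bibitem{Mu} W. M\"uller, Weyl's law for the cuspidal spectrum of $SL_n$, Ann. of Math. 165 (2007).

\bibitem{Oi} M. Oi, Depth preserving property of the local Langlands correspondence for quasi-split classical groups in a large residual characteristic, arXiv:1804.10901.

\bibitem{Ra} S. Raskin, $\mathcal W$-algebras and Whittaker categories, Selecta Math. 27 (2021).

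\bibitem{Rod} F. Rodier, Mod\`ele de Whittaker et caract\`eres de repr\'esentations, in Lecture Notes in Math. 466, 1975.

\bibitem{Roh} D. Rohrlich, Self-dual Artin representations, in \emph{Automorphic representations and $L$-functions}, Tata Inst. Fund. Res., 2013.

\bibitem{SS} P. Schneider, U. Stuhler, Representation theory and sheaves on the Bruhat--Tits building, Publ. Math. IH\'ES 85 (1997).

\bibitem{Ta} O. Ta\"ibi, Dimensions of spaces of level one automorphic forms for split classical groups using the trace formula, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).

\bibitem{TW} Y. Takanashi, S. Wakatsuki, Asymptotic behavior for twisted traces of self-dual and conjugate self-dual representations of $GL_n$, arXiv:2402.11945.

\bibitem{Xu} B. Xu, On the cuspidal support of discrete series for $p$-adic quasisplit $Sp(N)$ and $SO(N)$, Manuscripta Math. 154 (2017).

\bibitem{Yu} J.-K. Yu, Bruhat--Tits theory and buildings, in \emph{Ottawa lectures on admissible representations of reductive $p$-adic groups}, Fields Inst. Monogr. 26, 2009.

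\end{thebibliography}

\end{document}
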